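\documentclass[12pt,numbers=noenddot]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rc}{\mathcal{R}c}
\newcommand{\Sc}{\mathcal{S}c}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Di}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\reals}{\mathbb{R}}
\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title{Initial Data and Global Dynamics for the Generalised Einstein Equations}
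\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Abstract}

On a closed manifold, we classify the initial data of constant generalised mean curvature for generalised Ricci flat spacetimes, and we study their developments globally in time. Both problems are governed by Perelman's functional $\lambda$.

We prove that the evolution converges to the generalised Ricci flow, up to the first singular time of the latter, as the generalised scalar curvature of the spacetime tends to infinity. We show that the linear dilaton spacetime over a compact steady soliton is non-linearly future stable if and only if the soliton is a local maximum of $\lambda$. No integrability condition is needed. We also obtain future complete spacetimes from data far from any stationary solution, for instance from every K\"ahler metric on a compact Calabi-Yau manifold. A special case of our results is the future stability of the linearly expanding FLRW solution of the Einstein-scalar field system with exponential potential.

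\textit{MSc classification}: 53D18; 35Q76; 53E20; 83C05.

\textit{Key words:} generalised Einstein equations, constraint equations, generalised Ricci flow, future stability

\section{Introduction}

The initial value problem of general relativity has recently been carried over to generalised geometry. Cort\'es and Schiller \cite{CS} derived the constraint equations from a theory of hypersurfaces for exact Courant algebroids, with a view to the moduli spaces of initial data. Schiller \cite{S} then constructed maximal globally hyperbolic developments. For the analytic category and the constraints on surfaces, see \cite{BPS}. This paper addresses the two questions which come next: which initial data exist, and how do their developments behave at late times?

A generalised metric and a closed divergence operator on an exact Courant algebroid amount to a metric $g$, a closed three-form $H$ and a closed one-form $\xi$. Their generalised Ricci and scalar curvatures are
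\begin{equation*}
\Rc=\Ric-\tfrac14H^2+\nabla\xi+\tfrac12(\dd^*H+i_\xi H),\qquad
\Sc=R-\tfrac1{12}|H|^2+2\dv\xi-|\xi|^2 .
\end{equation*}
We study Lorentzian solutions $(M,\bar g,\bar H,\bar\xi)$ of dimension $n+1\ge3$ of
\begin{equation}\label{GE}
\Rc=0,\qquad \Sc=c .
\end{equation}
By the Bianchi identity, the first equation already forces $\Sc$ to be constant. The case $c=0$ is the system of \cite{CS,S}. If $c>0$, then (\ref{GE}) holds precisely when $(M\times S^1,\bar g+\dd y^2,\bar H,\bar\xi+\sqrt c\,\dd y)$ solves that system. So $c$ can be viewed as measuring the cohomology class of the dilaton one-form.

In section \ref{datasec}, we solve the constraints on a closed connected manifold $\Sigma$. Initial data are tuples $(g,H,\xi,K,T)$, where $K$ is the mixed-type generalised second fundamental form and $T$ the generalised mean curvature of \cite{CS}. We speak of \emph{CMC data} if $T$ is constant. The principal eigenvalue $\lambda$ and the linear space $\mathcal V$ of divergence-free two-tensors in the next statement are defined in section \ref{datasec}. For exact $\xi_0$, the number $\lambda$ is Perelman's functional \cite{P,OSW}, the lowest eigenvalue of $-4\Delta+R-\frac1{12}|H|^2$.

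\begin{theorem}\label{thmA}
Fix $c,T\in\reals$, a Riemannian generalised metric $(g,H)$ and a closed one-form $\xi_0$ on $\Sigma$. The set of pairs $(\xi,K)$ with $\xi\in[\xi_0]$ for which $(g,H,\xi,K,T)$ solves the constraint equations is
\begin{enumerate}
\item empty, if $\lambda<c-T^2$,
\item a single point, at which $K=0$, if $\lambda=c-T^2$,
\item in natural bijection with the sphere $(\mathcal V\setminus\{0\})/\reals_{>0}$, if $\lambda>c-T^2$.
\end{enumerate}
\end{theorem}

For the dynamics we assume $c>0$ and $\bar\xi=\dd f$, and we fix the \v Severa class, so that $H=H_0+\dd b$. In section \ref{flowsec}, we foliate the development of CMC data by CMC hypersurfaces and write $\bar g=-N^2\dd t^2+g(t)$. We call the resulting evolution the \emph{generalised Einstein flow}. It is to be compared with the gradient flow of $\lambda$,
\begin{equation}\label{GRF}
\partial_s(g+b)=-2P_\lambda,\qquad P_\lambda:=\Rc(g,H,\dd f_\lambda).
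\end{equation}
Herein, $e^{-f_\lambda/2}$ is a positive eigenfunction for $\lambda$. Up to diffeomorphisms, (\ref{GRF}) is the generalised Ricci flow \cite{OSW,GS}, and for $H=0$ it is Hamilton's Ricci flow. Its fixed points are the \emph{steady solitons}.

We call a sequence of CMC data for constants $c_i\to\infty$ \emph{adapted} to $(g_0,H_0)$ if $T_i>0$, $(g_i,H_i)\to(g_0,H_0)$ and $\sqrt{c_i}\,K_i$ is bounded in $C^\infty$. By Theorem \ref{thmA}, every $(g_0,H_0)$ has such sequences, for example with $(g_i,H_i)=(g_0,H_0)$ and $K_i=0$. Using the energy estimates of section \ref{energysec}, we prove the following in section \ref{limitsec}.

\begin{theorem}\label{thmB}
Let $(g_s,H_s)$, $s\in[0,s_1]$, be any solution of (\ref{GRF}) on $\Sigma$, and take a sequence of data adapted to $(g_0,H_0)$. For large $i$, the generalised Einstein flow exists for $0\le t\le\sqrt{c_i}\,s_1$, and
\[
(g_i,H_i,N_i)|_{t=\sqrt{c_i}\,s}\longrightarrow(g_s,H_s,1)\quad\text{in }C^\infty(\Sigma),\text{ uniformly in }s\in[0,s_1].
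\]
Moreover, $\sqrt{c_i}\,K_i$ stays bounded in $C^\infty$ and converges to $-P_\lambda(g_s,H_s)$ for every $s>0$.
\end{theorem}

Section \ref{stabsec} contains the global results. We call a solution \emph{future complete} if both $\bar g$ and the Einstein frame metric $e^{-2f/(n-1)}\bar g$ are future causally geodesically complete. A steady soliton $(g_*,H_*)$ with potential $f_*$ and with $\lambda_*:=\lambda(g_*,H_*)<c$ gives the \emph{linear dilaton solution} of (\ref{GE}), cf.\ \cite{ABEN},
\begin{equation}\label{bg}
\bar g=-\dd t^2+g_*,\qquad \bar H=H_*,\qquad f=f_*-\sqrt{c-\lambda_*}\;t .
\end{equation}

\begin{theorem}\label{thmC}
The solution (\ref{bg}) is future stable if and only if $(g_*,H_*)$ is a local maximum of $\lambda$. More precisely:
\begin{enumerate}
\item Let it be a local maximum, and let $\mathcal U$ be a neighbourhood of the data of (\ref{bg}). Then all sufficiently close initial data, CMC or not, have a future complete development. To the future of some Cauchy hypersurface, this is a generalised Einstein flow which stays in $\mathcal U$. As $t\to\infty$, its data converge smoothly to those of a solution of the form (\ref{bg}) with the same $\lambda_*$.
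\item If it is not a local maximum, then there are a neighbourhood $\mathcal U$ of the data of (\ref{bg}) and arbitrarily close CMC data whose flows leave $\mathcal U$, even modulo Courant algebroid automorphisms.
\end{enumerate}
\end{theorem}

The next result does not require the initial metric to be close to the limit. We call an Einstein metric \emph{strictly stable} if $\nabla^*\nabla-2\mathring R$ is positive on symmetric two-tensors.

\begin{theorem}\label{thmD}
Let $(g_s,H_s)$, $s\ge0$, be a solution of (\ref{GRF}), and take a sequence of data adapted to $(g_0,H_0)$. Assume one of the following.
\begin{enumerate}
\item Up to diffeomorphisms isotopic to the identity, $(g_s,H_s)$ converges to a local maximum of $\lambda$.
\item $H_i=0$, $K_i$ is symmetric, and $g_s/s$ converges up to diffeomorphisms to a strictly stable metric $g_*$ with $\Ric=-g_*/2$.
\end{enumerate}
Then, for large $i$, the generalised Einstein flow exists for all $t\ge0$ and is future complete. In case (i), it converges to a steady soliton. In case (ii), $\sqrt{c_i}\,g_i(t)/t$ converges to $g_*$ up to diffeomorphisms.
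\end{theorem}

\begin{corollary}\label{corE}
\begin{enumerate}
\item If $H_*=0$ and the universal cover of $(\Sigma,g_*)$ has a non-zero parallel spinor, then (\ref{bg}) is future stable for every $c>0$.
\item Let $g_0$ be any K\"ahler metric on a compact manifold with vanishing first Chern class. For all large $c$, the CMC data with metric $g_0$, $H=0$, $K=0$ and $T>0$ have a future complete development, and $g(t)$ converges to a Ricci flat metric.
\item Let $g_0$ be any metric on a closed orientable hyperbolic three-manifold whose Ricci flow exists for all time. For all large $c$, the corresponding data have a future complete development, and $g(t)/t$ converges up to diffeomorphisms to a metric of constant negative curvature.
\end{enumerate}
\end{corollary}

Theorem \ref{thmA} includes the case $c=0$. Theorems \ref{thmB} to \ref{thmD} apply to that case only through the products $M\times S^1$, and we make no claim about perturbations which destroy the product structure.

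We now relate these results to earlier work. For $n=3$ and $\bar H=0$, (\ref{GE}) becomes in the Einstein frame the Einstein-scalar field system for $\phi=-f/\sqrt2$ with potential $\frac c2e^{-\sqrt2\phi}$. Over a flat torus, (\ref{bg}) is its FLRW solution with scale factor $t_E^p$, where $t_E$ is cosmic time and $p=1$. For exponential potentials, future stability was proven by Ringstr\"om \cite{R} for $p>1$ and by Bernhardt \cite{B} for $2/3<p<1$. The threshold $p=1$ is recorded as open in \cite[\S1.1]{B}, and Corollary \ref{corE} (i) settles it. The closest result for curved slices is the stability of Lorentz cones due to Andersson and Moncrief \cite{AM}, which assumes an integrable moduli space.

That time evolution with large dilaton friction should approximate the renormalisation group flow is an idea from string theory, see \cite{ST,BOP}, where it is derived formally or for homogeneous metrics. We are not aware of a previous proof without symmetry. Theorem \ref{thmA} is modelled on the conformal method and on Isenberg's classification \cite{I}, with $\lambda$ in place of the Yamabe class. The parabolic counterpart of Theorem \ref{thmC} is due to Haslhofer and M\"uller \cite{HM} and to Lee \cite{L}. We also borrow two ideas: a Lyapunov function attached to a CMC foliation, from Fischer and Moncrief \cite{FM}, and the use of a \L ojasiewicz inequality for damped waves, from Haraux and Jendoubi \cite{HJ}.

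The proofs rest on two features of the generalised CMC gauge. The quantity $c-T^2$ is a perturbation of $\lambda$ and is monotone in time. Moreover, $K$ and the generalised Ricci tensor of the slices satisfy a damped wave system, in which the two Bismut connections absorb all linear first order terms involving $H$.

\subsection{Notation and Conventions}

All fields are smooth. Neighbourhoods and convergence refer to the $C^\infty$ topology. Forms carry the tensor norm, $H^2_{ij}=H_{ikl}H_j{}^{kl}$ and $(\dd^*H)_{jk}=-\nabla^iH_{ijk}$. For a two-tensor, $(K^2)_{ij}=K_{il}K^l{}_j$. We write
\[
\dv_f=\dv-i_{\nabla f},\qquad\Delta_f=\dv_f\nabla,\qquad\nabla^2_Hu=\nabla^2u+\tfrac12i_{\nabla u}H .
\]
We denote by $\mu$ the probability measure proportional to $e^{-f}\mathrm{vol}_g$, by $\|\cdot\|$ the norm of $L^2(\mu)$, and by $\|\cdot\|_j$ the $W^{j,2}$ norm defined by $g$ and $\mu$. Norms $C^r$ refer to a fixed metric. A star denotes a linear combination of metric contractions, and $\cR$ stands for any of $\Rm$, $\nabla H$, $\nabla^2f$, $H*H$ and $H*\nabla f$.

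On two-tensors we use the metric connection
\[
D_k\gamma_{ij}=\nabla_k\gamma_{ij}-\tfrac12H_{ki}{}^l\gamma_{lj}+\tfrac12H_{kj}{}^l\gamma_{il},
\]
which acts by the Bismut connection $\nabla^+$ on the first entry and by $\nabla^-$ on the second. In iterated derivatives, $D$ acts by $\nabla$ on the new entries. We put $L=D^*D$, the adjoint being taken in $L^2(\mu)$.

\section{The Space of Initial Data}\label{datasec}

In this section, we prove Theorem \ref{thmA}. Let $\Sigma$ be a spacelike hypersurface with future unit normal $\nn$ and second fundamental form $k=\bar g(\bar\nabla\nn,\cdot)$. Following \cite[\S5]{CS}, set
\[
K=k+\tfrac12i_\nn\bar H,\qquad T=\tr k-\bar\xi(\nn).
\]
A two-tensor has the two divergences
\[
(\delta_1^\xi\gamma)_k=(\nabla^j-\xi^j)\gamma_{jk}-\tfrac12H_k{}^{jl}\gamma_{jl},\qquad
(\delta_2^\xi\gamma)_k=(\nabla^j-\xi^j)\gamma_{kj}-\tfrac12H_k{}^{jl}\gamma_{jl}.
\]
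Mark ambient curvatures by a bar. By the generalised Gau\ss\ and Codazzi equations \cite[\S5.2]{CS}, we have $2\overline{\Rc}(\nn,\nn)+\overline{\Sc}=\Sc+T^2-|K|^2$, and the two normal-tangential parts of $\overline{\Rc}$ are $\delta^\xi_iK-\dd T$. The constraints for (\ref{GE}) are therefore
\begin{equation}\label{constr}
\Sc(g,H,\xi)+T^2-|K|^2=c,\qquad\delta_1^\xi K=\delta_2^\xi K=\dd T .
\end{equation}
Given $(g,H,\xi_0)$, define
\[
\mathcal V=\ker\delta_1^{\xi_0}\cap\ker\delta_2^{\xi_0},\qquad
\mathcal Lu=-4\Delta u+4\langle\xi_0,\dd u\rangle+\Sc(g,H,\xi_0)\,u .
\]
By the Krein-Rutman theorem, $\mathcal L$ has a simple real eigenvalue $\lambda$ with a positive eigenfunction $\varphi$. Its adjoint has a positive eigenfunction $\varphi^*$ with the same eigenvalue.

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $\xi=\xi_0-2\,\dd\log u$ with $u>0$, and $K=u^{-2}\sigma$. The pair $(\xi,K)$ determines $(u,\sigma)$ up to the scalings $(\ell u,\ell^2\sigma)$, $\ell>0$. We have $\Sc(g,H,\xi)=u^{-1}\mathcal Lu$ and $\delta_i^\xi K=u^{-2}\delta_i^{\xi_0}\sigma$. As $T$ is constant, (\ref{constr}) becomes
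\begin{equation}\label{lich}
\sigma\in\mathcal V,\qquad\mathcal Lu+(T^2-c)u=|\sigma|^2u^{-3}.
\end{equation}
Put $\kappa=\lambda+T^2-c$. Integration against $\varphi^*$ gives $\kappa\int u\varphi^*=\int|\sigma|^2u^{-3}\varphi^*$. Hence $\kappa\ge0$, with equality if and only if $\sigma=0$, in which case $u$ is a multiple of $\varphi$. This proves (i) and (ii).

Let $\kappa>0$ and $\sigma\ne0$. For $w=u/\varphi$, equation (\ref{lich}) reads
\[
\mathcal L'w:=-4\Delta w+\langle4\xi_0-8\,\dd\log\varphi,\dd w\rangle+\kappa w=pw^{-3},\qquad p=|\sigma|^2\varphi^{-4}.
\]
By the maximum principle, $\mathcal L'$ is invertible and $v=\mathcal L'^{-1}p$ is positive. If $\ell^4\max v^3\le1$, then $\ell v$ is a subsolution, and every large constant is a supersolution. Thus a positive solution exists. Since $pw^{-3}$ is non-increasing in $w$ and $\kappa>0$, the difference of two solutions cannot have a positive maximum. So every ray in $\mathcal V$ yields exactly one pair $(\xi,K)$.
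\end{proof}

\begin{remark}
For $\xi_0=0$, the space $\mathcal V$ is the $L^2$-orthogonal complement of the infinitesimal inner automorphisms $L_Xg+i_XH+\dd\alpha$. Taking $\sqrt{\lambda+T^2-c}$ as a radius, Theorem \ref{thmA} identifies the CMC data with $T>0$ over the set $\{\lambda<c\}$ with the conormal spaces of the gauge orbits. Their moduli space is thus formally the cotangent bundle of the corresponding moduli space of generalised metrics.
\end{remark}

\section{The Generalised Einstein Flow}\label{flowsec}

From now on $c>0$ and $\bar\xi=\dd f$. Consider $\bar g=-N^2\dd t^2+g$ and $\bar H=H+\dd t\wedge\partial_tb$, with $H=H_0+\dd b$ on the slices. Write $P=\Rc(g,H,\dd f)$ for the generalised Ricci tensor of a slice. By the definition of $K$ and $T$,
\begin{equation}\label{kin}
\partial_t(g+b)=2NK,\qquad\partial_t(e^{-f}\mathrm{vol}_g)=NT\,e^{-f}\mathrm{vol}_g .
\end{equation}

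\begin{lemma}
A solution of (\ref{GE}) satisfies
\begin{equation}\label{adm}
\partial_tK=-N(P+TK-2K^2)+\nabla_H^2N,\qquad\partial_tT=\Delta_fN-|K|^2N .
\end{equation}
\end{lemma}
\begin{proof}
Put $\alpha=K-k$. On vectors tangent to the slices,
\begin{gather*}
\overline{\Ric}=\Ric+N^{-1}(\partial_tk-\nabla^2N)+(\tr k)k-2k^2,\\
\bar\nabla^2f=\nabla^2f-\nn(f)k,\qquad\bar H^2=H^2+8\alpha^2,\\
-\tfrac12\overline{\dv}_f\bar H=-\tfrac12\dv_fH+N^{-1}(\partial_t\alpha-\tfrac12i_{\nabla N}H)+T\alpha-2(k\alpha+\alpha k).
\end{gather*}
The last line follows from (\ref{kin}) and the coordinate formula for the divergence of a form. Inserting these into $\overline{\Rc}=0$ gives the first equation. The second is $\overline{\Rc}(\nn,\nn)=0$, since
\[
\overline{\Ric}(\nn,\nn)=N^{-1}(\Delta N-\partial_t\tr k)-|k|^2,\qquad
\bar\nabla^2f(\nn,\nn)=\nn\nn f-N^{-1}\langle\nabla N,\nabla f\rangle
\]
and $\bar H^2(\nn,\nn)=4|\alpha|^2$.
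\end{proof}

A \emph{generalised Einstein flow} is a solution of (\ref{GE}) of this form for which $T$ is constant on each slice and $t$ is normalised by $\int N\dd\mu=1$. Its local theory follows the classical pattern and is proven in section \ref{appA}.

\begin{proposition}\label{local}
\begin{enumerate}
\item CMC data generate a unique maximal generalised Einstein flow. It continues beyond any finite time up to which $g^{-1}$ and the data stay bounded in $C^\infty$. The condition $\bar H=0$ is preserved.
\item Data sufficiently close to those of (\ref{bg}) have a development which contains, to the future of the initial hypersurface, a CMC Cauchy hypersurface. The data induced on it tend to those of (\ref{bg}) when the initial data do.
\end{enumerate}
\end{proposition}

To treat bounded and large $c$ together, we choose a constant $Q\ge1$ and set
\[
\eps=Q^{-2},\quad s=t/Q,\quad U=QK,\quad\tau=T/Q,\quad N=1+\eps\nu,\quad V=P+\tau U .
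\]
We will take $Q=1$ for Theorem \ref{thmC}, and $Q=\sqrt c$ for Theorems \ref{thmB} and \ref{thmD}.

\begin{lemma}
With $a=\int N|U|^2\dd\mu$, a generalised Einstein flow satisfies
\begin{align}
\partial_s(g+b)&=2NU,\qquad\partial_s\mu=\tau\nu\mu,\qquad\partial_s\tau=-\eps a,\label{e1}\\
\Delta_f\nu&=N|U|^2-a,\qquad{\textstyle\int}\nu\,\dd\mu=0,\label{e2}\\
\eps\,\partial_sU&=-NV+\eps(2NU^2+\nabla_H^2\nu),\label{e3}\\
\partial_sP&=NLU+F,\label{e4}
\end{align}
where $F=N\cR*U-\tau\nabla_H^2\nu+\eps\big(\nabla U*\nabla\nu+U*\nabla^2\nu+H*U*\nabla\nu+\nabla f*U*\nabla\nu\big)$.
\end{lemma}
\begin{proof}
Integrating the second equation of (\ref{adm}) gives $\partial_tT=-\eps a$. With this, (\ref{e1}) to (\ref{e3}) restate (\ref{kin}) and (\ref{adm}). For (\ref{e4}), apply Lemma \ref{var} with $\gamma=2NK$ and $\psi=NT$. The momentum constraint and $\dd T=0$ give $\delta_i\gamma=K*\nabla N$, whence
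\[
\partial_tP=L(NK)+N\cR*K+\nabla(K*\nabla N)+H*K*\nabla N-T\nabla_H^2N .
\]
Expand $L(NK)$ and multiply by $Q$.
\end{proof}

\begin{lemma}\label{dil}
CMC data satisfy $\lambda-\eps\|U\|^2\le c-T^2\le\lambda$. Let $j\ge n+4$, and let $g,g^{-1}$ be bounded in $C^{j+2}$ and $H,U$ in $C^{j+1}$. Then $\|\dd f\|_{j+1}\le C$, and $\|\dd f-\dd f_\lambda\|_{l+1}\le C\eps\|U\|_l$ for $l\le j$.
\end{lemma}
\begin{proof}
By (\ref{constr}), $e^{-f/2}$ is a positive eigenfunction of $-4\Delta+R-\frac1{12}|H|^2-\eps|U|^2$ with eigenvalue $c-T^2$. This is therefore the lowest eigenvalue, and the variational principle gives the first claim. The Harnack inequality and elliptic estimates bound $\dd f$, and likewise $\dd f_\lambda$. Subtracting the equations for $f$ and $f_\lambda$ gives $2\Delta_{(f+f_\lambda)/2}(f-f_\lambda)=\eps|U|^2+\mathrm{const}$, which implies the last claim.
\end{proof}

\section{Energy Estimates}\label{energysec}

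In this section, we derive estimates which are invariant under diffeomorphisms and uniform in $\eps\in(0,1]$ and in $c$. Put $j_0=n+4$, $m=\|U\|_{j_0}$ and
\[
S_j=\|\Rm\|_j+\|H\|_{j+1}+\|\dd f\|_{j+1}+\|U\|_j+\sqrt\eps\,\|U\|_{j+1}.
\]
Fix a reference metric $\mathring g$. For $j\ge j_0$, CMC data satisfy $(B_j)$ with constant $A$ if, after a diffeomorphism,
\begin{equation*}
A^{-1}\mathring g\le g\le A\mathring g,\qquad A^{-1}\le\tau\le A,\qquad S_j\le A .\tag{$B_j$}
\end{equation*}
Below, the positive constants $C,\kappa,\delta$ depend only on $A$ and $j$. Under $(B_{j_0})$, the measure $\mu$ is comparable to $\mathrm{vol}_g$, and the Poincar\'e and Sobolev inequalities hold uniformly. By Kato's inequality, the latter hold for tensors as well.

For $j\ge0$, write $X=D^jU$, $Y=D^jP$ and $Z=D^jV=Y+\tau X$, and define
\[
\En_j=\|Y\|^2+\|Z\|^2+2\eps\|DX\|^2,\qquad\Di_j=\|DX\|^2+\eps^{-1}\|Z\|^2 .
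\]
Then
\begin{equation}\label{ED}
\|X\|^2\le C\En_j,\qquad\En_j\le C(\eps\Di_j+\|X\|^2).
\end{equation}

\subsection{Elliptic Estimates}

\begin{lemma}\label{lapse}
If $(B_j)$ holds, then $\kappa\le N\le C$ and $\|\nu\|_{j+2}\le C$. Moreover, $\|\nu\|_{l+2}\le Cm\|U\|_l$ for $l\le j_0$.
\end{lemma}
\begin{proof}
We have $(-\Delta_f+\eps|U|^2)N=\eps a$, with $N>0$, $\int N\dd\mu=1$ and $0\le a\le\max|U|^2$. The weak Harnack inequality gives $N\ge\kappa$, and testing with $N$ gives $\|N\|_1\le C$. For any tensor $W$, integration by parts gives
\begin{equation}\label{ell}
\|\nabla^2W\|\le C(\|\Delta W\|+\|W\|_1).
\end{equation}
Apply this successively to $W=\nabla^l\nu$, $l\le j$, using (\ref{e2}) and the Poincar\'e inequality. The commutator $[\Delta,\nabla^l]\nu$ contains at most $l-1$ derivatives of $\Rm$, and multiplication by an element of $W^{j,2}$ is bounded on $W^{l,2}$. Hence $\|\nu\|_{l+2}\le C\|N|U|^2\|_l$, and the claims follow by induction on $l$.
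\end{proof}

Let $j>j_0$ and assume $(B_{j-1})$. Then the tensors
\begin{equation}\label{basic}
\Rm,\quad\nabla H,\quad\nabla^2f,\quad U,\quad P,\quad V,\quad\nabla^2\nu
\end{equation}
are bounded in $W^{j-1,2}$, while $H,\nabla f,\nu,\nabla\nu$ are bounded pointwise. Each product occurring below carries at most $j+1$ derivatives on factors from (\ref{basic}). Since $j>n+3$, a factor with at most $(j+1)/2$ derivatives is bounded pointwise. So such a product is bounded in $L^2$ unless one factor carries $j$ or more derivatives. In that case we call it \emph{principal}.

\begin{lemma}\label{top}
Let $j>j_0$ and assume $(B_{j-1})$. Then $1+S_j$ and $1+\sqrt{\En_j}$ are comparable, and
\[
\|U\|_j+\|\nu\|_{j+2}\le C(1+\|X\|),\qquad\sqrt\eps\,\|\nu\|_{j+3}\le C(1+\|X\|+m\sqrt{\En_j}).
\]
\end{lemma}
\begin{proof}
Since $D-\nabla=H*$, we have $\sqrt{\En_j}\le C(1+S_j)$, the bound for $\|U\|_j$, and $\|P\|_j+\sqrt\eps\|U\|_{j+1}\le C(1+\sqrt{\En_j})$. The energy constraint and the definition of $P$ give
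\begin{gather*}
\Delta f=|\nabla f|^2-\tfrac16|H|^2+\eps|U|^2-\tr P+c-T^2,\\
\dd^*H=2P^{\mathrm{antisym}}-i_{\nabla f}H,\qquad\Ric=P^{\mathrm{sym}}+\tfrac14H^2-\nabla^2f .
\end{gather*}
The first equation and (\ref{ell}) with $W=\nabla^jf$ bound $\|\nabla^{j+2}f\|$ by $C(1+\sqrt{\En_j})$.

For a tensor-valued form $W$, the Weitzenb\"ock formula gives $\|\nabla W\|\le C(\|\dd^\nabla W\|+\|\dv W\|+\|W\|)$. Apply this to $\nabla^jH$, using $\dd H=0$, and to $\nabla^{j-1}\Rm$, using that $\dd^\nabla\Rm=0$ and that $\dv\Rm$ is linear in $\nabla\Ric$. No commutator term is principal. Thus $\|\nabla^{j+1}H\|$ and $\|\nabla^j\Rm\|$ obey the same bound, and so does $S_j$.

Finally, apply (\ref{ell}) and (\ref{e2}) to $W=\nabla^j\nu$ and $W=\nabla^{j+1}\nu$. In the first case, the principal terms of $\Delta W$ are bounded multiples of $\nabla^jU$. In the second, they are bounded multiples of
\[
\nabla^jU,\quad\nabla^{j+2}\nu,\quad U*\nabla^{j+1}U,\quad\nabla\nu*\nabla^j\cR .
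\]
As $|U|+|\nabla\nu|\le Cm$, the claims follow.
\end{proof}

\subsection{Hyperbolic Estimates}

A prime denotes the derivative with respect to $s$.

\begin{proposition}\label{energy}
Along a generalised Einstein flow, the following holds.
\begin{enumerate}
\item If $(B_{j_0})$ holds and $\eps m\le\delta$, then $\En_0'\le-\kappa\Di_0+C\|U\|^2$.
\item If $j>j_0$ and $(B_{j-1})$ holds, then $\En_j'\le C(1+\En_j)$. If moreover $\Lambda>0$ and $\eps(m+\Lambda)\le\delta$, then $\En_j'\le-\Lambda\En_j+C_\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
Differentiating (\ref{e3}) and (\ref{e4}), we obtain
\[
\eps\partial_sX=-NZ+\eps r_j,\qquad\eps\partial_sDX=-NDZ+\eps r_{j+1},\qquad\partial_sY=NLX+\tilde r,
\]
where
\begin{align*}
r_l&=-[D^l,\nu]V+D^l(2NU^2+\nabla_H^2\nu)+[\partial_s,D^l]U,\\
\tilde r&=\eps[D^j,\nu]LU+N[D^j,L]U+D^jF+[\partial_s,D^j]P .
\end{align*}
Consequently, $\partial_sZ=NLX+\tilde r-\eps^{-1}\tau NZ+\tau r_j-\eps aX$. The leading terms of $\frac12\En_j'$ are
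\[
\int\Big(\langle Y+Z,LX\rangle-\eps^{-1}\tau|Z|^2-2\langle DZ,DX\rangle\Big)N\,\dd\mu .
\]
Integrate the first term by parts and use $Y+Z=2Z-\tau X$. The terms containing $DZ$ cancel, and there remains
\[
-\tau\int\big(|DX|^2+\eps^{-1}|Z|^2\big)N\,\dd\mu+\eps\int\langle\dd\nu\otimes(Y+Z),DX\rangle\,\dd\mu .
\]
The second term is at most $Cm\En_j$. By (\ref{e1}), so are the contributions of $\eps aX$ and of the time derivatives of $g$ and $\mu$. Hence
\begin{equation}\label{master}
\En_j'\le-\kappa\Di_j+Cm\En_j+C\varrho\sqrt{\En_j},\qquad\varrho:=\|r_j\|+\sqrt\eps\,\|r_{j+1}\|+\|\tilde r\| .
\end{equation}

To estimate $\varrho$, note that the variation of the connection $D$ has the form $\nabla(NU)+NH*U$, up to permutation of entries. The curvature of $D$ is of type $\cR$, and $D$ is torsion-free on the derivative entries. Therefore $[D^j,L]U$ contains at most $j$ derivatives of $U$ and of $\cR$ in total.

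For $j=0$, Lemma \ref{lapse} gives
\[
\|r_0\|\le C\|U\|,\qquad\|r_1\|\le Cm(\|V\|+\|U\|_1),\qquad\|\tilde r\|\le C(\|U\|+\eps m\|U\|_1).
\]
So $\varrho\le C(\|U\|+m\sqrt{\En_0})$, and (i) follows from (\ref{master}), (\ref{ED}) and Young's inequality.

For $j>j_0$, the principal terms of $r_j$, $\sqrt\eps\,r_{j+1}$ and $\tilde r$ are bounded multiples of
\begin{gather*}
\nabla^jU,\quad\nabla^{j+2}\nu,\quad U*\nabla^j\cR,\quad\nabla\nu*\nabla^j\cR,\quad\nabla\nu*\nabla^jV,\\
\sqrt\eps\,U*\nabla^{j+1}U,\quad\eps\nabla\nu*\nabla^{j+1}U,\quad\sqrt\eps\,\nabla^{j+3}\nu .
\end{gather*}
By Lemma \ref{top}, $\varrho\le C(1+\|X\|+m\sqrt{\En_j})$. Since $m\le A$, the first claim of (ii) follows. Next, $\|X\|^2=\int\langle D^{j-1}U,D^*X\rangle\dd\mu\le C(\|DX\|+\|X\|)$, so that $\|X\|^2\le C(1+\Di_j^{1/2})$. With (\ref{ED}), inequality (\ref{master}) now yields
\[
\En_j'+\Lambda\En_j\le-\big(\kappa-C\eps(m+\Lambda)\big)\Di_j+C(1+\Lambda)(1+\Di_j^{3/4}).
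\]
If $C\eps(m+\Lambda)\le\kappa/2$, the right hand side is bounded above.
\end{proof}

\begin{corollary}\label{prop}
Assume that $(B_{j_0})$ holds with a fixed constant $A$ on $[0,s_*)$.
\begin{enumerate}
\item If $s_*<\infty$, then each $S_j$ is bounded in terms of $A$ and of bounds for $s_*$ and $S_j(0)$. The flow continues beyond $s_*$.
\item For each $j$ there are $\delta_j,C_j>0$, depending only on $A$ and a bound for $S_j(0)$, such that $\eps m\le\delta_j$ on $[0,s_*)$ implies $S_j\le C_j$ there.
\item If $s_*=\infty$ and $m\to0$, then each $S_j$ is bounded.
\end{enumerate}
\end{corollary}
\begin{proof}
The bounds follow by induction on $j$ from Lemma \ref{top} and Proposition \ref{energy} (ii). For (i) use its first inequality, and for (ii) the second with $\Lambda=\delta/2$. For (iii), use the first up to a time after which $m\le\delta/2$, and the second afterwards.

In (i), all covariant derivatives of $\partial_s(g+b)=2NU$ are bounded. Integration in time, as in \cite[\S14]{Ham}, turns the covariant bounds into bounds in $C^\infty$. Thus Proposition \ref{local} (i) applies.
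\end{proof}

\section{The Generalised Ricci Flow as a Limit}\label{limitsec}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $Q=\sqrt{c_i}$, so that $\eps\to0$ and $\tau^2=1-\eps(c_i-T^2)$. We mostly drop the index $i$. By Lemma \ref{dil}, each $S_j(0)$ is bounded independently of $i$. Put $r=j_0+2$, fix a small $\rho>0$, and let
\[
A_0=1+\max_s\|P_\lambda(g_s,H_s)\|_{C^r}+\sup_i\|V(0)\|_{C^r}.
\]
Let $\sigma_i\le s_1$ be the supremum of the times up to which the flow exists and satisfies
\begin{equation}\label{boot}
\|g-g_s\|_{C^r}+\|H-H_s\|_{C^r}<\rho,\qquad\|U\|_{C^r}<A_0,\qquad\tau>\tfrac12 .
\end{equation}
For large $i$, these conditions hold at $s=0$. On $[0,\sigma_i)$, Lemma \ref{dil} gives $\tau=1+O(\eps)$ and $(B_{j_0})$ with a constant independent of $i$. By Corollary \ref{prop} (i), the flow extends beyond $\sigma_i$, and $g,H,\dd f,U,\nu$ are bounded in $C^\infty$ on $[0,\sigma_i]$, uniformly in $i$.

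In what follows, $O(\cdot)$ refers to every $C^j$ norm. We have $N=1+O(\eps)$, $P=P_\lambda+O(\eps)$ by Lemma \ref{dil}, and $\partial_sP=O(1)$ by (\ref{e4}). Thus (\ref{e3}) gives $\eps\partial_sV=-V+O(\eps)$, and so
\begin{equation}\label{layer}
U=-P_\lambda(g,H)+e^{-s/\eps}V(0)+O(\eps).
\end{equation}
It follows that $\partial_s(g+b)=-2P_\lambda(g,H)$, up to an error whose time integral is $O(\eps)$.

Extend $(g,H)$ constantly from $[0,\sigma_i]$ to $[0,s_1]$. By the Arzel\`a-Ascoli theorem, every subsequence has a further subsequence along which $\sigma_i$ converges and $(g,H)$ converges uniformly with values in $C^\infty$. On $[0,\lim\sigma_i]$, the limit solves (\ref{GRF}) with initial value $(g_0,H_0)$. By uniqueness for the generalised Ricci flow \cite{GS}, it equals $(g_s,H_s)$. Therefore $(g,H)-(g_s,H_s)\to0$ in $C^\infty$, uniformly on $[0,\sigma_i]$.

Together with (\ref{layer}), this shows that (\ref{boot}) still holds at $\sigma_i$ for large $i$. Hence $\sigma_i=s_1$. The statement about $K$ is (\ref{layer}).
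\end{proof}

\section{Future Stability and Completeness}\label{stabsec}

\subsection{A Lyapunov Function}

Let $(g_*,H_*)$ be a steady soliton and write $H=H_*+\dd b$. We use the \L ojasiewicz-Simon inequality of \cite[\S5]{L}, see \cite{HM} for $H=0$: there are $\theta\in(0,\frac12]$, $C>0$ and a neighbourhood of $(g_*,0)$ in $C^3$ on which
\begin{equation}\label{loj}
|\lambda-\lambda_*|^{1-\theta}\le C\|P_\lambda\|_{L^2}.
\end{equation}
Fix $r\ge j_0+2$ and $A_0\ge1$. Let $\mathcal U_\rho$ be the set of CMC data with
\[
\|g-g_*\|_{C^r}+\|b\|_{C^r}+\|U\|_{C^r}<\rho,\qquad(2A_0)^{-1}<\tau<2A_0 .
\]
For small $\rho$, these data satisfy $(B_{j_0})$ with a constant independent of $\rho$ and $\eps$, by Lemma \ref{dil}. The same lemma shows that $\Phi:=T^2-c+\lambda_*$ obeys
\begin{equation}\label{Phi}
\lambda_*-\lambda\le\Phi\le\lambda_*-\lambda+\|U\|^2 .
\end{equation}

\begin{lemma}\label{lyap}
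There are $\rho_0,\eta,\kappa,C>0$, independent of $\eps$, with the following property. While a flow lies in $\mathcal U_{\rho_0}$ modulo automorphisms, $\Psi:=\Phi+\eta\En_0$ satisfies
\[
\Phi'\le0,\qquad\Psi'\le-\kappa\En_0,\qquad|\Psi|^{1-\theta}\le C\sqrt{\En_0}.
\]
\end{lemma}
\begin{proof}
By (\ref{e1}) and Lemma \ref{lapse}, $\Phi'=2\eps^{-1}\tau\tau'=-2\tau a\le-\kappa\|U\|^2$. For small $\rho_0$, Proposition \ref{energy} (i) applies. For small $\eta$, we obtain $\Psi'\le-\kappa(\|U\|^2+\Di_0)$ with a smaller $\kappa$, and (\ref{ED}) gives the second claim.

By Lemma \ref{dil}, $\|P_\lambda\|\le\|P\|+C\|U\|\le C\sqrt{\En_0}$. The third claim now follows from (\ref{loj}) and (\ref{Phi}), because $\En_0$ is bounded and $\theta\le\frac12$.
\end{proof}

\begin{proposition}\label{unif}
Let $(g_*,H_*)$ be a local maximum of $\lambda$, let $r$ be large and $\rho$ small. Then there is a neighbourhood $\mathcal O$ of $(g_*,0,0)$, independent of $\eps$, with the following property. The flow of any CMC data with $(g,b,U)\in\mathcal O$ and $A_0^{-1}\le\tau\le A_0$ exists for all $s\ge0$ and stays in $\mathcal U_\rho$. Every $C^j$ norm of $U$ is integrable in time and tends to zero, $\Phi\to0$, and $(g,b)$ converges smoothly to a steady soliton with $\lambda=\lambda_*$.
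\end{proposition}
\begin{proof}
Put $q=\frac{2-3\theta}{2-2\theta}\in(0,1)$ and fix an integer $J\ge(r+n)/(1-q)$. Start with a neighbourhood $\mathcal O$ on which $S_J$ is bounded. Take $\rho\le\rho_0$ so small that on $\mathcal U_\rho$ we have $\lambda\le\lambda_*$ and $m\le\delta_J$, with $\delta_J$ from Corollary \ref{prop} (ii). As long as the flow stays in $\mathcal U_\rho$, we then have $S_J\le C_J$ and, by (\ref{Phi}),
\begin{equation}\label{pos}
\Phi\ge0,\qquad\eta\En_0\le\Psi\le\Psi(0).
\end{equation}
By Lemma \ref{lyap}, where $\Psi>0$,
\[
-(\Psi^{\theta/2})'\ge\kappa\Psi^{\theta/2-1}\En_0\ge\kappa'\En_0^{q/2}.
\]
If $\Psi$ reaches zero, then $\En_0$ vanishes from that time on. In either case, $\int\|U\|^q\dd s\le C\Psi(0)^{\theta/2}$.

The Sobolev inequality and interpolation \cite[\S12]{Ham} give
\[
\|U\|_{C^r}\le C\|U\|_{r+n}\le C\|U\|^q\|U\|_J^{1-q}\le C\|U\|^q,
\]
and $N$ is bounded in $C^r$. Therefore
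\begin{gather*}
\|(g+b)(s)-(g+b)(0)\|_{C^r}\le C\Psi(0)^{\theta/2},\qquad\|U\|_{C^r}\le C\Psi(0)^{q/2},\\
|\tau^2-\tau(0)^2|=\eps|\Phi-\Phi(0)|\le\Psi(0).
\end{gather*}
As $\mathcal O$ shrinks, $\Psi(0)\to0$ uniformly in $\eps$, by (\ref{Phi}) and Lemma \ref{dil}. So, for small $\mathcal O$, the flow cannot reach the boundary of $\mathcal U_\rho$. By Corollary \ref{prop} (i), it is global.

Lemma \ref{lyap} gives $\Psi'\le-\kappa\Psi^{2-2\theta}$, so $\Psi\to0$. By (\ref{pos}), $\Phi$ and $\En_0$ tend to zero, and hence so does $m$. By Corollary \ref{prop} (iii), all $S_j$ are bounded. Interpolation now bounds every covariant derivative of $U$ by a multiple of the integrable function $\|U\|^q$. Hence $(g,b)$ converges smoothly. The limit has $P_\lambda=0$ since $\En_0\to0$, and $\lambda=\lambda_*$ by (\ref{Phi}).
\end{proof}

\begin{lemma}\label{complete}
Let a flow exist for all $t\ge0$, with $N\to1$, $\tr k\to0$ and $T\to T_\infty>0$ uniformly. Assume that $\max|\nabla N|$ and the maximal norm of the negative part of $k$ are integrable in $t$. Then the flow is future complete.
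\end{lemma}
\begin{proof}
Let $\Omega=1$ or $\Omega=e^{-f/(n-1)}$. Along a future inextendible causal geodesic of $\Omega^2\bar g$ we have $t\to\infty$, as $\Sigma$ is compact. Write its velocity as $p\,\Omega^{-2}(\nn+v)$, with $p>0$, $v$ tangent to the slices and $|v|_g\le1$. The geodesic equation gives
\[
\frac{\dd}{\dd t}\log p=-v(N)-Nk(v,v)+(1-|v|^2)\,\partial_t\log\Omega,
\]
and the affine length is $\int N\Omega^2p^{-1}\dd t$.

If $\Omega=1$, then $p$ is bounded above. In the other case, $\partial_tf=N(\tr k-T)$ shows that $\partial_t\log\Omega\to h:=T_\infty/(n-1)$ uniformly. Then $\log\Omega=ht+o(t)$ and $\log p\le ht+o(t)$. In both cases the affine length is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Take $Q=1$, and $A_0$ with $A_0^{-1}<\sqrt{c-\lambda_*}<A_0$.

(i) By Proposition \ref{local} (ii), it suffices to treat CMC data. Apply Proposition \ref{unif}, with $r$ large and $\rho$ small according to $\mathcal U$. Lemma \ref{dil} controls $\dd f$ and $T$ and shows that they converge. By Lemma \ref{lapse}, the hypotheses of Lemma \ref{complete} are satisfied.

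(ii) There are $(g,b)$ arbitrarily close to $(g_*,0)$ with $\lambda_*<\lambda<c$. By Theorem \ref{thmA} (ii), they carry CMC data with $K=0$ and $T=\sqrt{c-\lambda}$. These are close to the data of (\ref{bg}), and $\Phi(0)=\lambda_*-\lambda<0$.

Suppose that such a flow stays in $\mathcal U_{\rho_0}$ modulo automorphisms. Then it is global by Corollary \ref{prop} (i), and $\Psi$ is bounded. By Lemma \ref{lyap}, $\En_0$ is integrable, so it tends to zero along a sequence of times. By the same lemma, $\Psi$ and hence $\Phi$ tend to zero along this sequence. This contradicts $\Phi\le\Phi(0)<0$.
\end{proof}

\subsection{Large Data}

\begin{proof}[Proof of Theorem \ref{thmD}]
Take $Q=\sqrt{c_i}$.

(i) Let $(g_*,H_*)$ be the limit, and let $\mathcal O$ be as in Proposition \ref{unif} with $A_0=2$. After a diffeomorphism isotopic to the identity, $H_s-H_*$ is exact and tends to zero. By Hodge theory, it has a primitive $b_s\to0$ which depends continuously on it. So there is $s_1>0$ with $(g_{s_1},b_{s_1},-P_\lambda)\in\mathcal O$. By Theorem \ref{thmB}, the data of the $i$-th flow at time $s_1$ lie in $\mathcal O$ for large $i$, and $\tau\to1$. Since $\mathcal O$ is independent of $\eps$, Proposition \ref{unif} and Lemma \ref{complete} apply.

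(ii) Here $\bar H=0$. For $\ell>0$, the rescaling
\[
(g,U,s,\eps,c)\longmapsto(g/\ell,\,U,\,s/\ell,\,\eps/\ell,\,\ell c)
\]
maps flows to flows. It fixes $N,\tau,P$ and multiplies $\En_j$ by $\ell^{j+2}$. With $r=j_0+2$, set
\[
d(s)=\inf_{\chi\in\mathrm{Diff}(\Sigma)}\Big(\|\chi^*g(s)/s-g_*\|_{C^r}+\|\chi^*U(s)-g_*/2\|_{C^r}\Big).
\]
For solutions of (\ref{GRF}), define $d$ with $U=-P_\lambda$. Where it is small, $d$ is continuous under smooth convergence of $(g,U)$, because isometries between $C^r$-bounded metrics are $C^{r+1}$-bounded.

For a Ricci flow, $\hat g=g/s$ solves $\partial\hat g/\partial\log s=-2\Ric-\hat g$. In DeTurck's gauge, the linearisation at $g_*$ is the negative operator $-\nabla^*\nabla+2\mathring R$. The principle of linearised stability \cite[\S9.1]{Lu}, cf.\ \cite{Ye}, and parabolic smoothing give a small $\rho>0$ and a function $\omega$ with $\omega(S)\to0$ as $S\to\infty$, such that the following holds. If $H=0$ and $g(1)$ has $C^r$ distance at most $\rho$ from $g_*$ up to diffeomorphisms, then the solution of (\ref{GRF}) exists for all $s\ge1$, and $d(S)\le\omega(S)$ for $S\ge2$.

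Choose $s_1\ge1$ such that the given solution has $d<\rho/2$ on $[s_1,\infty)$. For large $i$, let $[s_1,\sigma_i)$ be the maximal interval on which the $i$-th flow exists and has $d<\rho$. By Theorem \ref{thmB}, $\sigma_i\to\infty$. On this interval, Lemma \ref{dil} shows that $\tau=1+O(\eps/s)$ and that the data rescaled with $\ell=s$ satisfy $(B_{j_0})$ uniformly. In particular, if $\sigma_i<\infty$, then the flow continues and $d(\sigma_i)=\rho$.

Suppose that the rescaled data satisfy $(B_{j-1})$ uniformly, and put $\hat\En=s^{j+2}\En_j$. Proposition \ref{energy} (ii) gives $s\hat\En'\le C(1+\hat\En)$. With $\Lambda=j+3$, it also gives $s\hat\En'\le-\hat\En+C$ as soon as $\eps/s$ is small, hence after a time independent of $i$. By induction, every $S_j$ of the rescaled data is bounded independently of $s$ and $i$.

Now take any sequence of these flows, repetitions allowed, and finite times $s_{(l)}\to\infty$ in the closures of their intervals. Fix $S\ge2$ and rescale with $\ell=s_{(l)}/S$. By the Cheeger-Gromov compactness theorem, after passing to a subsequence and applying diffeomorphisms, the data at the new time $1$ form an adapted sequence. Its limit metric has distance at most $\rho$ from $g_*$. Theorem \ref{thmB} on $[1,S]$ gives $\limsup d(s_{(l)})\le\omega(S)$. As $S$ and the initial subsequence are arbitrary, $d(s_{(l)})\to0$.

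This excludes that $\sigma_i<\infty$ for infinitely many $i$. Applied to a single global flow, it gives $d(s)\to0$, and by the bounds on $S_j$ the convergence up to diffeomorphisms is smooth. Finally, $k$ is eventually positive definite, $\tr k\to0$ and $\tau\to1$. Lemma \ref{lapse} for the rescaled data gives $N-1=O(1/s)$ and $|\nabla N|=O(s^{-3/2})$. Thus Lemma \ref{complete} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corE}]
A metric as in (i) is Ricci flat and linearly stable \cite{DWW}, and its infinitesimal Ricci flat deformations are integrable \cite{AKWW}. By \cite[Theorem A]{Has}, it is therefore a local maximum of $g\mapsto\lambda(g,0)$, with value zero. Since $\lambda(g,\dd b)\le\lambda(g,0)$, it is also a local maximum among generalised metrics, and Theorem \ref{thmC} applies.

In (ii), the Ricci flow of $g_0$ converges smoothly to a Ricci flat K\"ahler metric \cite{Cao}, which is as in (i). So Theorem \ref{thmD} (i) applies. The limit is a compact steady soliton with $H=0$, hence Ricci flat.

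In (iii), the manifold is atoroidal and not a graph manifold. Hence the thin part in Perelman's long-time decomposition is eventually empty, and $g_s/s$ converges up to diffeomorphisms to the metric of curvature $-1/4$, see \cite[\S\S90--92]{KL}. This metric is strictly stable, by Koiso's Bochner formula \cite[12.H]{Be} on trace-free tensors and by the sign of the Einstein constant on multiples of the metric. So Theorem \ref{thmD} (ii) applies.
\end{proof}

\section{Appendix A: The Local Theory}\label{appA}

We prove Proposition \ref{local}. For $c=0$, developments are constructed in \cite{S}. We give a short argument for general $c$, using the gauge for the two-form potential introduced there.

\paragraph{Developments.}
On $\reals\times\Sigma$, fix a product metric with connection $\mathring\nabla$. Write $\bar H=H+\dd B$, where $H$ is the initial three-form, and put
\[
W^a=\bar g^{bc}(\bar\Gamma-\mathring\Gamma)^a_{bc}+\bar\nabla^af,\qquad\beta_b=-\bar g^{ac}\mathring\nabla_aB_{cb}.
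\]
The equations
\[
\overline{\Rc}^{\,\mathrm{sym}}=\tfrac12L_W\bar g,\qquad\overline{\Rc}^{\,\mathrm{antisym}}=-\tfrac12\dd\beta,\qquad\overline{\Sc}-\tr\overline{\Rc}=c
\]
form a quasi-linear wave system for $(\bar g,B,f)$ with principal part $\bar g^{ab}\partial_a\partial_b$. At $t=0$, prescribe $f$ and
\[
\bar g=-\dd t^2+g,\quad\partial_t\bar g_{ij}=2k_{ij},\quad B=0,\quad\partial_tB=2(K-k),\quad\partial_tf=\tr k-T,
\]
and choose $\partial_t\bar g_{0a}$ such that $W=0$. Then also $\beta=0$ at $t=0$. The system has a unique local solution, which depends continuously on the data \cite{Rbook}. If $H$ and $K-k$ vanish, then $B=0$.

We now use the Bianchi identities $\bar\delta_1\overline{\Rc}=\bar\delta_2\overline{\Rc}=\frac12\dd\overline{\Sc}$. Their difference shows that the closed form $\dd\beta$ satisfies $\overline{\dv}_f\dd\beta=0$. At $t=0$, its tangential part vanishes because $\beta=0$, and its normal part vanishes by (\ref{constr}). By uniqueness for Maxwell's equations, $\dd\beta=0$.

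The sum of the Bianchi identities now reads $\overline{\dv}_f(L_W\bar g)=\dd\,\overline{\dv}W$. This is a linear homogeneous wave equation for $W$. At $t=0$, the momentum constraint gives $(\bar\nabla_\nn W)^\parallel=0$, and the energy constraint gives $\bar g(\bar\nabla_\nn W,\nn)=0$. Thus $W=0$, and (\ref{GE}) holds.

\paragraph{The foliation.}
In a development of CMC data, let $T[w]$ be the generalised mean curvature of the normal graph of $w$. By (\ref{adm}), the map $(w,z)\mapsto(T[w]-z,\int w\,\dd\mu)$, $z\in\reals$, has the derivative
\[
(w,z)\longmapsto\Big(\Delta_fw-|K|^2w-z,\ {\textstyle\int}w\,\dd\mu\Big).
\]
This has index zero on H\"older spaces, and testing with $w$ shows that it is injective. So the CMC hypersurfaces near $\Sigma$ form a smooth one-parameter family. Its normal velocity $N$ satisfies $\int N\dd\mu=1$ and $(\Delta_f-|K|^2)N=z$. Testing with $N$ gives $z\le0$, and the strong maximum principle gives $N>0$. The family is therefore a foliation, and following its normal lines yields the flow.

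The same application of the implicit function theorem, at a slice $t=t_0>0$ of (\ref{bg}) and with the spacetime as a parameter, proves (ii).

\paragraph{Uniqueness and continuation.}
Given two flows with the same data, their products with $S^1$ are developments of the same data for $c=0$. By geometric uniqueness \cite{S}, they are isomorphic near the initial hypersurface, by a map which fixes it pointwise. The CMC foliation of the product is locally unique by the argument above, since the additional term $-\sqrt c\,\partial_yw$ integrates to zero against $w$. So the isomorphism preserves the leaves, their normal lines and the normalised time, and the two flows agree.

Finally, (\ref{kin}), (\ref{adm}) and (\ref{e2}) express all time derivatives in terms of the data on a slice. A flow which is bounded in $C^\infty$ therefore extends smoothly to the final time, and joins smoothly to the flow starting there. \qed

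\section{Appendix B: The Variation of the Generalised Ricci Tensor}

The following formula is known in more precise forms, cf.\ \cite{L,SSV}. We verify the version that we need. The sign $\equiv$ denotes equality modulo terms $\cR*\gamma$, and $\delta_i=\delta_i^{\dd f}$.

\begin{lemma}\label{var}
Consider a variation with $\dot g+\dot b=\gamma$, $\dot H=\dd\dot b$ and $(e^{-f}\mathrm{vol}_g)^{\displaystyle\cdot}=\psi\,e^{-f}\mathrm{vol}_g$. Put $w=\frac12(\delta_1\gamma+\delta_2\gamma)$ and $v=\frac12(\delta_1\gamma-\delta_2\gamma)$. Then
\[
\dot P\equiv\tfrac12L\gamma+(\nabla w)^{\mathrm{sym}}+\tfrac12i_wH+\tfrac12\dd v-\nabla_H^2\psi .
\]
\end{lemma}
\begin{proof}
Write $h=\dot g$, $\beta=\dot b$ and $\vartheta_j=H_j{}^{kl}\beta_{kl}$. Then $w=\dv_fh-\frac12\vartheta$, $v=\dv_f\beta$ and $\dot f=\frac12\tr h-\psi$. The contribution of $\psi$ is evident, so let $\psi=0$. The variation formulas for $\Ric$ and $\nabla^2$, and the expansion of $\dd\beta$, give
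\begin{align*}
(\Ric+\nabla^2f)^{\displaystyle\cdot}&\equiv-\tfrac12\Delta_fh+(\nabla\dv_fh)^{\mathrm{sym}},\\
(-\tfrac14H^2)^{\displaystyle\cdot}_{ij}&\equiv-\tfrac12(\nabla\vartheta)^{\mathrm{sym}}_{ij}-\tfrac12H_i{}^{kl}\nabla_k\beta_{lj}+\tfrac12H_j{}^{kl}\nabla_k\beta_{il}.
\end{align*}
The density $\varpi=e^{-f}\sqrt{\det g}$ is fixed, and $(\dv_fH)^{ij}=\varpi^{-1}\partial_k(\varpi H^{kij})$. Varying $H$ and the three inverse metrics, we find
\[
(-\tfrac12\dv_fH)^{\displaystyle\cdot}_{ij}\equiv\tfrac12\big(-\Delta_f\beta+\dd v+i_wH\big)_{ij}-\tfrac12H_i{}^{kl}\nabla_kh_{lj}+\tfrac12H_j{}^{kl}\nabla_kh_{il}.
\]
By the definition of $D$,
\[
(L\gamma)_{ij}\equiv-\Delta_f\gamma_{ij}-H_i{}^{kl}\nabla_k\gamma_{lj}+H_j{}^{kl}\nabla_k\gamma_{il}.
\]
Adding the three variations gives the formula.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CS} V. Cort\'es, O. Schiller. Exterior generalised geometry. arXiv:2507.12362.
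\bibitem{S} O. Schiller. The initial value problem for the generalised Einstein equations. arXiv:2601.05041.
\bibitem{BPS} S. Bunk, M. Pino Carmona, C. S. Shahbazi. The Cauchy problem for gradient generalized Ricci solitons on a bundle gerbe. Preprint, 2025.
\bibitem{P} G. Perelman. The entropy formula for the Ricci flow and its geometric applications. arXiv:math/0211159.
\bibitem{OSW} T. Oliynyk, V. Suneeta, E. Woolgar. A gradient flow for worldsheet nonlinear sigma models. \emph{Nucl. Phys. B} 739, 2006.
\bibitem{GS} M. Garcia-Fernandez, J. Streets. \emph{Generalized Ricci Flow}. AMS, 2021.
\bibitem{ABEN} I. Antoniadis, C. Bachas, J. Ellis, D. V. Nanopoulos. An expanding universe in string theory. \emph{Nucl. Phys. B} 328, 1989.
\bibitem{R} H. Ringstr\"om. Power law inflation. \emph{Comm. Math. Phys.} 290, 2009.
\bibitem{B} L. Bernhardt. Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion. arXiv:2508.15303.
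\bibitem{AM} L. Andersson, V. Moncrief. Einstein spaces as attractors for the Einstein flow. \emph{J. Differential Geom.} 89, 2011.
\bibitem{ST} C. Schmidhuber, A. A. Tseytlin. On string cosmology and the RG flow in 2d field theory. \emph{Nucl. Phys. B} 426, 1994.
\bibitem{BOP} I. Bakas, D. Orlando, P. M. Petropoulos. Ricci flows and expansion in axion-dilaton cosmology. arXiv:hep-th/0610281.
\bibitem{I} J. Isenberg. Constant mean curvature solutions of the Einstein constraint equations on closed manifolds. \emph{Class. Quantum Grav.} 12, 1995.
\bibitem{HM} R. Haslhofer, R. M\"uller. Dynamical stability and instability of Ricci-flat metrics. \emph{Math. Ann.} 360, 2014.
\bibitem{L} K.-H. Lee. The stability of generalized Ricci solitons. \emph{J. Geom. Anal.} 33, 2023. arXiv:2201.02264.
\bibitem{FM} A. E. Fischer, V. Moncrief. Hamiltonian reduction and perturbations of continuously self-similar $(n+1)$-dimensional Einstein vacuum spacetimes. \emph{Class. Quantum Grav.} 19, 2002.
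\bibitem{HJ} A. Haraux, M. A. Jendoubi. Convergence of bounded weak solutions of the wave equation with dissipation and analytic nonlinearity. \emph{Calc. Var. PDE} 9, 1999.
\bibitem{Ham} R. S. Hamilton. Three-manifolds with positive Ricci curvature. \emph{J. Differential Geom.} 17, 1982.
\bibitem{Lu} A. Lunardi. \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}. Birkh\"auser, 1995.
\bibitem{Ye} R. Ye. Ricci flow, Einstein metrics and space forms. \emph{Trans. Amer. Math. Soc.} 338, 1993.
\bibitem{DWW} X. Dai, X. Wang, G. Wei. On the stability of Riemannian manifold with parallel spinors. \emph{Invent. Math.} 161, 2005.
\bibitem{AKWW} B. Ammann, K. Kr\"oncke, H. Weiss, F. Witt. Holonomy rigidity for Ricci-flat metrics. \emph{Math. Z.} 291, 2019.
\bibitem{Has} R. Haslhofer. Perelman's lambda-functional and the stability of Ricci-flat metrics. \emph{Calc. Var. PDE} 45, 2012.
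\bibitem{Cao} H.-D. Cao. Deformation of K\"ahler metrics to K\"ahler-Einstein metrics on compact K\"ahler manifolds. \emph{Invent. Math.} 81, 1985.
\bibitem{KL} B. Kleiner, J. Lott. Notes on Perelman's papers. \emph{Geom. Topol.} 12, 2008.
\bibitem{Be} A. L. Besse. \emph{Einstein Manifolds}. Springer, 1987.
\bibitem{Rbook} H. Ringstr\"om. \emph{The Cauchy Problem in General Relativity}. EMS, 2009.
\bibitem{SSV} J. Streets, C. Strickland-Constable, F. Valach. Ricci flow on Courant algebroids. arXiv:2402.11069.
\end{thebibliography}
\end{document}
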